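\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{\mathbf{E}}
\DeclareMathOperator{\brk}{brk}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Res}{Res}

\title{Short character sums of polynomials in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-trivial character modulo a prime $p$, evaluated at any admissible polynomial of degree $d$, has cancellation over every box of side $p^{1/4+\kappa}$, once the number of variables is large in terms of $d$ and $\kappa$. This answers a question of Pierce and Xu in high dimensions. When the leading form is nonsingular, we lower the exponent $1/4$ to $1/(4d)$.
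\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Burgess \cite{burgess} proved that a non-trivial character $\chi$ modulo a prime $p$ has cancellation over every interval of length $p^{1/4+\kappa}$. It is natural to expect the same of $\chi(F(x))$, where $F$ is a form in $n$ variables and $x$ runs over a box. This is known for binary quadratic forms and for products of independent linear forms, by work of Chang \cite{chang}, Bourgain--Chang \cite{BC} and Chu \cite{chu1}. For a general form, the best result is due to Pierce and Xu \cite{PX}. It requires sides of length $p^{\beta_n+\kappa}$ with $\beta_n=\frac12-\frac{1}{2(n+1)}$, an exponent that tends to $1/2$ as $n$ grows. Pierce and Xu ask whether $p^{1/4+\kappa}$ suffices for all admissible forms \cite[\S 1.3.2]{PX}. Recently, Chu \cite{chu2} obtained exponents close to $1/d$ for polynomials of degree $d$ whose leading form has a singular locus of large codimension. In this paper, we give a positive answer to the question of Pierce and Xu when $n$ is large, with no condition on singularities, and we improve Chu's limiting exponent by a factor of four.

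\subsection{The main theorem}

Let $\chi$ be a character of $\bF_p^{\times}$ of order $\Delta>1$, extended by $\chi(0)=0$. A {\bf box} is a product $\fB \subset \bZ^n$ of finite intervals of integers, and its {\bf sides} are the cardinalities of these intervals. For $F \in \bF_p[x_1,\ldots,x_n]$, put
\begin{displaymath}
S(F,\fB)=\sum_{x \in \fB} \chi(F(x)).
\end{displaymath}

Suppose $F \ne 0$, and write $F=g^{\Delta} h$ with $h$ free of non-constant $\Delta$th powers. Away from the zeros of $g$, the character sees only $h$. We define the {\bf essential dimension} $\ed_{\chi}(F)$ to be the least $m$ such that $h$ is a polynomial in $m$ linear forms. Following \cite{PX}, we call $F$ {\bf admissible} if $\ed_{\chi}(F)=n$. We do not require $F$ to be homogeneous.

\begin{theorem} \label{thm:main}
Let $d \ge 2$ and $0<\kappa \le 1/8$. There is an integer $n_0 \le \kappa^{-C}$, where $C$ depends only on $d$, with the following property. If $F \ne 0$ has degree at most $d$ and $\ed_{\chi}(F)>n_0$, then
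\begin{displaymath}
S(F,\fB) \ll_{n,d,\kappa} \vert \fB \vert \, p^{-\kappa}
\end{displaymath}
for every box $\fB$ with all sides at least $p^{1/4+\kappa}$. In particular, this holds for every admissible polynomial of degree at most $d$ in $n>n_0$ variables.
\end{theorem}

The estimate is uniform in $p$, in $\chi$, in the coefficients of $F$ and in the position of the box. For fixed $d$ and large $n$, it replaces $\beta_n$ by $1/4+O(n^{-1/C})$.

\subsection{Shorter sums}

We deduce Theorem~\ref{thm:main} from a finer statement, which says that a large sum over a small box forces $F$ to be built from forms of low degree. Call two non-zero polynomials {\bf equivalent} if their ratio is a $\Delta$th power in $\bF_p(x_1,\ldots,x_n)$.

\begin{theorem} \label{thm:inverse}
Let $2 \le k \le d$ and $0<\kappa \le 1/(4k)$. There is an integer $n_0 \le \kappa^{-C}$, where $C$ depends only on $d$, with the following property. Suppose $F \ne 0$ has degree at most $d$, and is not equivalent to a polynomial in at most $n_0$ forms of degree less than $k$. Then:
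\begin{enumerate}
\item[(a)] If all sides of $\fB$ are at least $p^{1/(2k)+\kappa}$, then $S(F,\fB) \ll_{n,d,\kappa} \vert \fB \vert \, p^{-\kappa}$.
\item[(b)] If $2k>d$ and all sides of $\fB$ are at least $p^{1/(4k)+\kappa}$, then $S(F,\fB) \ll_{n,d,\kappa} \vert \fB \vert \, p^{-\kappa^2}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is the case $k=2$ of (a). For polynomials of degree at most three, (b) improves its exponent from $1/4$ to $1/8$. Taking $\kappa=1/8$ there, we see that the question of Pierce and Xu has a positive answer in degrees two and three as soon as $n$ exceeds an absolute constant.

The {\bf Birch rank} $\brk(f)$ of a form $f$ is the codimension of the locus $\{\nabla f=0\}$ in affine $n$-space over $\overline{\bF}_p$. A nonsingular form of degree prime to $p$ has Birch rank $n$. For forms of large Birch rank, we have an explicit result.

\begin{theorem} \label{thm:birch}
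Let $d \ge 2$ and $0<\kappa \le 1/8$. Suppose $F$ has degree $d$, and its leading form has Birch rank at least $d\,4^{d+6}\kappa^{-6}$. Then
\begin{displaymath}
S(F,\fB) \ll_{n,d,\kappa} \vert \fB \vert \, p^{-\kappa^2}
\end{displaymath}
for every box $\fB$ with all sides at least $p^{1/(4d)+\kappa}$.
\end{theorem}

The closest earlier result is \cite[Theorem~1.1]{chu2}. It gives the exponent $1/(d-1)$ when the Birch rank is at least $2^{d-2}(d-1)^2(d+1)$, and its proof gives exponents decreasing to $1/d$ as the rank grows. We need a larger rank than Chu does, but the boxes we treat are much smaller.

\subsection{Transference}

The three theorems rest on one principle. Let $f=(f_1,\ldots,f_m)$ be a tuple of polynomials of degree at most $k$, and suppose that just one of them has a leading form of degree $k$ and large Birch rank. Let $x$ run over a box of side $H$. The values $f(x)$ may be far from equidistributed in $\bF_p^m$. We show that there is nevertheless a direction $b \in \bF_p^m$ such that the average of any bounded function at $f(x)$ is controlled by its averages along progressions $f(x)+ub$ of length nearly $H^k$ (Theorem~\ref{thm:transfer}).

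To apply this, we write $F$, up to equivalence, as $G(f_1,\ldots,f_m)$ with $m$ minimal. Minimality prevents $G$ from degenerating along $b$. What remains is a sum in one variable, of length nearly $H^k$. Weil's bound handles it when $H^k>p^{1/2}$, and Burgess's bound does when $H^k>p^{1/4}$ and $G$ is linear along $b$.

\subsection{Some examples}

The following examples show what it would take to lower our exponents.

\begin{example}
Let $F=a+x_1^d+\cdots+x_n^d$, with $p>d$. The leading form has Birch rank $n$, and the values of $F$ on $[1,H]^n$ lie in $(a,a+nH^d]$. If the exponent $1/(4d)$ in Theorem~\ref{thm:birch} could be lowered, for even one $n$, then every run of consecutive quadratic residues would have length $O(p^{1/4-c})$ for some $c>0$. This would improve on Burgess's exponent.
\end{example}

\begin{example}
Let $F=Q(x_1^2+\cdots+x_n^2)$, where $n \ge 3$ and $Q \in \bF_p[t]$ is square-free of degree at least two. This polynomial is admissible. It is inhomogeneous and its leading form has Birch rank one, so neither \cite{PX} nor \cite{chu2} applies. Theorem~\ref{thm:main} does apply when $n$ is large. An exponent below $1/4$ would show that $\chi(Q(u))$ cannot be constant on an interval of length $p^{1/2-c}$. Estimating character sums of that length is open even for $Q=t^2+1$; see \cite[\S 1]{chu2}.
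\end{example}

\subsection{Further directions}

Our method needs many variables, and we do not settle the question of Pierce and Xu for small $n$; for instance, we say nothing about binary forms. When $d \ge 4$, we also do not know whether $n_0$ in Theorem~\ref{thm:main} can be taken independent of $\kappa$. In another direction, Theorem~\ref{thm:transfer} applies to arbitrary bounded functions, and so it should be useful for other trace functions as well.

\subsection{Notation}

The following symbols recur below.
\begin{description}
\item[$e(\theta)$, $e_p(a)$] $\exp(2\pi i \theta)$ and $e(a/p)$
\item[$\Vert \theta \Vert$] the distance from $\theta$ to the nearest integer
\item[$\vert x \vert$] the sup norm of a vector, or the cardinality of a set
\item[$v_1,\ldots,v_n$] the standard basis of $\bZ^n$
\item[$\avg$] the average over a finite set
\item[$H$-box] a box with all sides between $H$ and $2H$
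\item[$R(k,m,\eps)$] the number $k\,4^{k+1}(m/\eps)^3$
\end{description}

\section{The large spectrum of a polynomial map} \label{s:spectrum}

\textit{In this section and the next, we fix $k \ge 2$, $m,n \ge 1$ and $0<\eps \le 1$. Implied constants may depend on these four quantities.}

\subsection{Setup} \label{ss:setup}

Let $f=(f_1,\ldots,f_m)$ be polynomials in $\bF_p[x_1,\ldots,x_n]$ of degree at most $k$. We assume that $f_1$ has degree $k$, and that its leading form has Birch rank at least $R=R(k,m,\eps)$. A {\bf direction} is a non-zero vector $b \in \bF_p^m$ such that $b_i=0$ whenever $\deg f_i<k$.

Let $H$ be an integer with $p^{\eps/k} \le H \le p$, and let $\fB$ be an $H$-box. For $\lambda \in \bF_p^m$, put
\begin{displaymath}
E(\lambda)=\avg_{x \in \fB} e_p(\lambda \cdot f(x)).
\end{displaymath}
The {\bf large spectrum} is the set $\fM$ of $\lambda$ with $\vert E(\lambda) \vert \ge p^{-2m}$. It contains $0$. Our aim is to show that $\fM$ is thin in some direction.

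\begin{proposition} \label{prop:cover}
Suppose $p$ is sufficiently large in terms of $k$, $m$, $n$ and $\eps$. Then there are a direction $b$ and a set $\Lambda \subset \bF_p^m$ with $\vert \Lambda \vert \le p^{2\eps}$ such that every $\lambda \in \fM$ satisfies
\begin{displaymath}
\Vert (\lambda-\lambda') \cdot b/p \Vert \le p^{\eps} H^{-k}
\end{displaymath}
for some $\lambda' \in \Lambda$.
\end{proposition}

The proof occupies the rest of this section, and we assume throughout that $p$ is large. Put
\begin{displaymath}
s=k-1, \qquad \ell=\lceil m/\eps \rceil, \qquad Z=p^{\eps/k}, \qquad \eta=Z^s H^{-k}.
\end{displaymath}
Let $X$ be the set of $x \in \bZ^n$ with $\vert x \vert<Z$. We have $Z^n \le \vert X \vert \le \vert X-X \vert \ll Z^n$. Let $T \colon (\bZ^n)^k \to \bF_p^m$ be the $k$-fold finite difference of $f$. This is a symmetric multilinear map, and its $i$th component $T_i$ vanishes if $\deg f_i<k$. Thus every non-zero value of $T$ is a direction.

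\subsection{Weyl differencing}

The two lemmas here follow Birch \cite[\S\S 2--3]{birch}. Their use over $\bF_p$, uniformly in the coefficients, is in the spirit of Schmidt \cite{schmidt-exp}; see also \cite{chu2}. For $\lambda \in \bF_p^m$, let
\begin{displaymath}
A_{\lambda}=\{ x \in X^s \mid \Vert \lambda \cdot T(x,v_i)/p \Vert<\eta \text{ for } 1 \le i \le n \}.
\end{displaymath}

\begin{lemma} \label{lem:weyl}
If $\lambda \in \fM$ then $\vert A_{\lambda} \vert \ge p^{-3m2^s} \vert X-X \vert^s$.
\end{lemma}

\begin{proof}
Lift $\lambda \cdot f$ to an integer polynomial of degree at most $k$, and let $M$ be $1/p$ times its $k$-fold difference. This is a real symmetric multilinear form, congruent to $\lambda \cdot T/p$ modulo $1$ on integer points. Put $P=2H$. Let $N(Y;\tau)$ be the number of tuples $x=(x_1,\ldots,x_s)$ of integer vectors with $\vert x_j \vert<Y$ for all $j$ and $\Vert M(x,v_i) \Vert<\tau$ for all $i$.

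Differencing $s$ times and summing the resulting geometric series gives
\begin{displaymath}
\vert E(\lambda) \vert^{2^s} \ll P^{-nk} \sum_{\vert x_1 \vert, \ldots, \vert x_s \vert<P} \ \prod_{i=1}^n \min(P, \Vert M(x,v_i) \Vert^{-1}).
\end{displaymath}
Fix $x_1,\ldots,x_{s-1}$, and split the range of $x_s$ into $2^n$ boxes with sides at most $P$. Suppose two points of one such box give vectors $(M(x,v_i))_i$ in the same half-open cube of side $1/P$, modulo $1$. Then their difference satisfies the inequalities that define $N(P;1/P)$. Summing over the cubes, we obtain
\begin{equation} \label{eq:weyl}
\vert E(\lambda) \vert^{2^s} \ll P^{-ns} (\log P)^n N(P;1/P).
\end{equation}

We now use Davenport's shrinking lemma \cite[Lemma~12.6]{davenport}, which is the following statement. Let $L_1,\ldots,L_n$ be real linear forms with symmetric coefficient matrix, let $a>1$, and let $N_0(z)$ count the $y \in \bZ^n$ with $\vert y \vert<az$ and $\Vert L_i(y) \Vert<z/a$ for all $i$. Then $N_0(z_2) \ll_n (z_2/z_1)^n N_0(z_1)$ for $0<z_1 \le z_2 \le 1$.

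Apply this to $x_1,\ldots,x_s$ in turn, with the other variables fixed. If the current tolerance is $\tau \le 1/P$, we take $a=(P/\tau)^{1/2}$, $z_2=(P\tau)^{1/2}$ and $z_1=z_2Z/P$. This replaces the range $P$ by $Z$ and the tolerance $\tau$ by $\tau Z/P$, at the cost of a factor $O((P/Z)^n)$. Hence
\begin{displaymath}
N(P;1/P) \ll (P/Z)^{ns} N(Z;Z^sP^{-k}) \le (P/Z)^{ns} \vert A_{\lambda} \vert.
\end{displaymath}
With \eqref{eq:weyl}, this gives $\vert A_{\lambda} \vert \gg p^{-2m2^s} (\log p)^{-n} Z^{ns}$. The lemma follows, since $p$ is large.
\end{proof}

\begin{lemma} \label{lem:zeros}
The number of $y \in (X-X)^s$ with $T_1(y,v_i)=0$ for all $i$ is $O(Z^{ns-R})$.
\end{lemma}

\begin{proof}
Let $V$ be the cone in affine $ns$-space over $\overline{\bF}_p$ defined by these equations. On the diagonal $y=(x,\ldots,x)$, the equations are $s!$ times the partial derivatives of the leading form of $f_1$. As $p>k$, the intersection of $V$ with the diagonal has dimension at most $n-R$. The diagonal has codimension $n(s-1)$, and it meets every component of $V$ at the origin. Thus $\dim V \le ns-R$.

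By B\'ezout's theorem, the degrees of the components of $V$ sum to at most $s^n$. So $V$ has at most $s^n Y^{\dim V}$ points in any product of sets of size $Y$ \cite[Lemma~1.7]{xu}. Finally, $(X-X)^s$ is a product of intervals of $O(Z)$ integers, and it injects into $\bF_p^{ns}$ since $Z \le p^{1/2}$.
\end{proof}

\subsection{Common directions}

We next show that a bounded number of elements of $\fM$ are simultaneously small on some direction. The argument is an approximate version of Lovett's observation \cite{lovett} that zero sets of multilinear maps are positively correlated.

\begin{lemma} \label{lem:common}
Let $\lambda_1,\ldots,\lambda_N \in \fM$, with $N \le \ell^2$. Then there is a direction $b$ such that $\Vert \lambda_{\nu} \cdot b/p \Vert \le 2^s \eta$ for all $\nu$.
\end{lemma}

\begin{proof}
Choose $t_1,\ldots,t_N \in (X-X)^s$ independently and uniformly at random. A given $x \in X^s$ lies in $A_{\lambda_{\nu}}+t_{\nu}$ with probability $\vert A_{\lambda_{\nu}} \vert/\vert X-X \vert^s$. By Lemma~\ref{lem:weyl}, we can therefore fix the $t_{\nu}$ so that
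\begin{displaymath}
A=X^s \cap \bigcap_{\nu=1}^N (A_{\lambda_{\nu}}+t_{\nu})
\end{displaymath}
has density at least $\sigma=p^{-3m2^s\ell^2}$ in $X^s$.

For $x^0,x^1 \in X^s$ and $\omega \in \{0,1\}^s$, put $x^{\omega}=(x_1^{\omega_1},\ldots,x_s^{\omega_s})$. By $s$ applications of the Cauchy--Schwarz inequality, there are at least $\sigma^{2^s} \vert X \vert^{2s}$ pairs $(x^0,x^1)$ such that $x^{\omega} \in A$ for all $\omega$. Take such a pair, and let $y=x^0-x^1$. For each $\nu$ and $i$, multilinearity gives
\begin{displaymath}
T(y,v_i)=\sum_{\omega} (-1)^{\omega_1+\cdots+\omega_s} \, T(x^{\omega}-t_{\nu},v_i).
\end{displaymath}
Since $x^{\omega}-t_{\nu} \in A_{\lambda_{\nu}}$, we conclude that
\begin{equation} \label{eq:small}
\Vert \lambda_{\nu} \cdot T(y,v_i)/p \Vert \le 2^s \eta \quad \text{for all $\nu$ and $i$.}
\end{equation}
Each $y$ comes from at most $\vert X \vert^s$ pairs. So \eqref{eq:small} holds for at least $p^{-3m4^s\ell^2} Z^{ns}$ elements $y$ of $(X-X)^s$.

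On the other hand, $\ell \le 2m/\eps$, and so
\begin{displaymath}
Z^R=p^{4^{k+1}m^3/\eps^2} \ge p^{4m4^s\ell^2}.
\end{displaymath}
As $p$ is large, Lemma~\ref{lem:zeros} shows that some $y$ satisfying \eqref{eq:small} has $T_1(y,v_i) \ne 0$ for some $i$. We take $b=T(y,v_i)$.
\end{proof}

\subsection{A single direction}

The direction in Lemma~\ref{lem:common} depends on the chosen elements of $\fM$. We remove this dependence by the pigeonhole principle and Ruzsa's packing argument \cite{ruzsa}.

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Write $j\fM$ for the $j$-fold sumset of $\fM$, with $0\fM=\{0\}$. Since $\vert \ell\fM \vert \le p^m \le p^{\ell\eps}$, there is some $0 \le j<\ell$ with $\vert (j+1)\fM \vert \le p^{\eps} \vert j\fM \vert$. Put $\fN=j\fM$ and $\eta'=\ell 2^s \eta$. For a direction $b$, let
\begin{displaymath}
\fN_b=\{ \mu \in \fN \mid \Vert \mu \cdot b/p \Vert \le \eta' \}.
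\end{displaymath}
Any $\ell$ elements of $\fN$ can be written as sums using at most $\ell^2$ elements of $\fM$ in total. By Lemma~\ref{lem:common}, they lie in a common $\fN_b$. Thus $\sum_b \vert \fN_b \vert^{\ell} \ge \vert \fN \vert^{\ell}$. There are at most $p^m$ directions, so we can fix one with
\begin{displaymath}
\vert \fN_b \vert \ge p^{-m/\ell} \vert \fN \vert \ge p^{-\eps} \vert \fN \vert.
\end{displaymath}

Let $\Lambda$ be a maximal subset of $\fM$ such that $\Vert (\lambda-\lambda') \cdot b/p \Vert>2\eta'$ for all distinct $\lambda,\lambda' \in \Lambda$. The sets $\lambda+\fN_b$, for $\lambda \in \Lambda$, are disjoint and lie in $(j+1)\fM$. Hence $\vert \Lambda \vert \, p^{-\eps} \vert \fN \vert \le p^{\eps} \vert \fN \vert$, that is, $\vert \Lambda \vert \le p^{2\eps}$. By maximality, every $\lambda \in \fM$ satisfies $\Vert (\lambda-\lambda') \cdot b/p \Vert \le 2\eta'$ for some $\lambda' \in \Lambda$. It remains to note that $2\eta'=\ell 2^k p^{\eps s/k} H^{-k} \le p^{\eps}H^{-k}$ for large $p$.
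\end{proof}

\section{The transference theorem}

Let $g \colon \bF_p^m \to \bC$ be a function with $\vert g \vert \le 1$, let $b \in \bF_p^m$, and let $L$ be a positive integer. For $y \in \bF_p^m$, we define
\begin{displaymath}
U_{b,L}\,g(y)=\max_{a,I} \ \frac{1}{L} \Big\vert \sum_{u \in I} e_p(au) \, g(y+ub) \Big\vert,
\end{displaymath}
where $a$ ranges over $\bF_p$, and $I$ over all intervals of at most $L$ integers. This quantity is at most $1$, and it measures the cancellation of $g$ on the line through $y$ in the direction $b$.

\begin{theorem} \label{thm:transfer}
Let $f$ be as in \S \ref{ss:setup}, let $\fB$ be an $H$-box with $H \le p$, and let $L$ be an integer with $2 \le L \le \min(p, p^{-\eps}H^k)$. Then there is a direction $b$ such that
\begin{displaymath}
\avg_{x \in \fB} g(f(x)) \ll p^{2\eps} \avg_{x \in \fB} U_{b,L}\,g(f(x))+p^{-1}
\end{displaymath}
for every $g \colon \bF_p^m \to \bC$ with $\vert g \vert \le 1$.
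\end{theorem}

\begin{proof}
We may assume that $p$ is large, as otherwise any direction will do. The hypothesis on $L$ gives $H \ge p^{\eps/k}$, so Proposition~\ref{prop:cover} provides $b$ and $\Lambda$. Write $g(y)=\sum_{\lambda} \hat{g}(\lambda) e_p(\lambda \cdot y)$. By Parseval's identity and Cauchy--Schwarz, $\sum_{\lambda} \vert \hat{g}(\lambda) \vert \le p^{m/2}$.

For $\nu \in \bZ/L\bZ$, define a function on $\bR/\bZ$ by $\phi_{\nu}(\theta)=\max(0,1-L\Vert \theta-\nu/L \Vert)$. These functions form a partition of unity. Let $J$ be the set of $\nu$ such that $\phi_{\nu}(\lambda \cdot b/p) \ne 0$ for some $\lambda \in \fM$. If $\nu \in J$ then $\Vert \nu/L-\lambda' \cdot b/p \Vert<2/L$ for some $\lambda' \in \Lambda$, and so $\vert J \vert \le 4p^{2\eps}$. The sum $\sum_{\nu \in J} \phi_{\nu}(\lambda \cdot b/p)$ equals $1$ for $\lambda \in \fM$, and always lies in $[0,1]$. Therefore
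\begin{equation} \label{eq:split}
\avg_{x \in \fB} g(f(x))=\sum_{\lambda} \hat{g}(\lambda) E(\lambda)
=\sum_{\nu \in J} \sum_{\lambda} \hat{g}(\lambda) E(\lambda) \phi_{\nu}(\lambda \cdot b/p)+O(p^{m/2-2m}).
\end{equation}
The error term is $O(p^{-1})$.

Fix $\nu \in J$. We have the absolutely convergent expansion
\begin{displaymath}
\phi_{\nu}(\theta)=\frac{1}{L} \sum_{u \in \bZ} w(u/L) \, e(u\theta-u\nu/L), \qquad w(t)=\Big( \frac{\sin \pi t}{\pi t} \Big)^2.
\end{displaymath}
So the inner sum on the right of \eqref{eq:split} equals
\begin{equation} \label{eq:piece}
\avg_{x \in \fB} \ \frac{1}{L} \sum_{u \in \bZ} w(u/L) \, e(-u\nu/L) \, g(f(x)+ub).
\end{equation}
Write $-\nu/L=a/p+\beta$ with $a \in \bZ$ and $\vert \beta \vert \le 1/p \le 1/L$. Both $w(t)$ and $w'(t)$ are $O(1/(1+t^2))$. Hence, on the interval $(qL,(q+1)L]$ with $q \in \bZ$, the function $u \mapsto w(u/L)e(\beta u)$ has supremum and total variation $O(1/(1+q^2))$. Summing by parts on each such interval, and then summing over $q$, we find that \eqref{eq:piece} is $\ll \avg_{x \in \fB} U_{b,L}\,g(f(x))$. The theorem follows from the bound on $\vert J \vert$.
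\end{proof}

\section{Presentations of polynomials}

\textit{In this section, $p>d$ and $F \in \bF_p[x_1,\ldots,x_n]$ is non-zero of degree at most $d$.}

\subsection{Definitions}

A {\bf presentation} of $F$ of {\bf level} $j$ consists of a tuple $f=(f_1,\ldots,f_m)$ of non-zero forms of degrees between $1$ and $j$, and a polynomial $G \in \bF_p[y_1,\ldots,y_m]$, such that:
\begin{itemize}
\item $G$ has degree at most $d$ when $y_i$ is given the weight $\deg f_i$;
\item $G(f)$ is non-zero and equivalent to $F$.
\end{itemize}
We call $m$ the {\bf size} of the presentation, and allow $m=0$. A presentation of level $j$ is {\bf minimal} if no presentation of level $j$ has smaller size.

Passing to a presentation has little effect on character values. Indeed, write $F/G(f)=(A/B)^{\Delta}$ with $A$ and $B$ coprime polynomials. Then $A$ divides $F$ and $B$ divides $G(f)$, and so
\begin{equation} \label{eq:same}
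\chi(F(x))=\chi(G(f(x))) \quad \text{whenever } F(x)G(f(x)) \ne 0.
\end{equation}

\subsection{Finding a form of large rank}

Breaking forms of small rank into forms of lower degree is a standard technique \cite{schmidt-density, GT}. Moshkovitz and Woodruff \cite{MW} observed that the bounds become polynomial if one asks for only a single good form of top degree, and they used minimal decompositions to produce one-variable polynomials. We follow their idea, working up to equivalence.

We use the following consequence of a theorem of Baily and Lampert \cite[Theorem~1.4]{BL}. There is a constant $c=c(d) \ge 1$ such that any form $h$ over $\bF_p$ of degree between $2$ and $d$ is a sum of at most $c \brk(h)^2$ products of two forms of lower degree, defined over $\bF_p$. (They prove the stronger bound $O_d(\brk(h) \log(\brk(h)+1))$.)

\begin{proposition} \label{prop:rank}
Let $2 \le k \le d$ and $0<\eps \le 1/2$. There is an integer $n_0 \le \eps^{-C}$, depending only on $d$, $k$ and $\eps$, with $C=C(d)$, such that one of the following holds:
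\begin{enumerate}
\item[(a)] $F$ has a presentation of level $k-1$ and size at most $n_0$.
\item[(b)] For some $k \le j \le d$, the polynomial $F$ has a minimal presentation of level $j$ and size $m \le n_0$, in which $\deg f_1=j$ and $\brk(f_1) \ge R(j,m,\eps)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m_d=d$ and $m_{j-1}=\lceil 2c\,m_j R(j,m_j,\eps)^2 \rceil$, and let $n_0=m_{k-1}$. Then $m_d \le \cdots \le m_{k-1}$, and $n_0$ is bounded by a power of $1/\eps$ depending only on $d$.

Suppose (b) fails. We show by descending induction that $F$ has a presentation of level $j$ and size at most $m_j$, for each $k-1 \le j \le d$. For $j=d$, we use the non-zero homogeneous components of $F$ of positive degree. Suppose the claim holds for some $j \ge k$, and take a minimal presentation of level $j$. Since (b) fails, each of its forms of degree $j$ has Birch rank less than $R(j,m_j,\eps)$. Write each such form as a sum of at most $cR(j,m_j,\eps)^2$ products of two forms whose degrees are positive and add up to $j$, and substitute these expressions into $G$. The weighted degree does not increase. We obtain a presentation of level $j-1$ and size at most $m_{j-1}$. The case $j=k-1$ of the claim is (a).
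\end{proof}

\subsection{Restriction to lines}

We have no control over the direction in Theorem~\ref{thm:transfer}, and the forms $f_i$ need not be algebraically independent. The next proposition shows that neither point matters for a minimal presentation.

\begin{proposition} \label{prop:lines}
Let $(f,G)$ be a minimal presentation of $F$ of level $j$. Let $b \in \bF_p^m$ be non-zero, with $b_i=0$ whenever $\deg f_i<j$. Then there is a non-zero $D \in \bF_p[x_1,\ldots,x_n]$ of degree at most $2d^2$ with the following property. For each $x \in \bF_p^n$ with $D(x) \ne 0$, the polynomial $G(f(x)+tb) \in \bF_p[t]$ is non-zero, has degree at most $d/j$, and has a root in $\overline{\bF}_p$ whose multiplicity is not divisible by $\Delta$.
\end{proposition}

\begin{proof}
After reordering, and making an invertible linear change among the forms of degree $j$, we may assume that $\deg f_1=j$ and $b=(1,0,\ldots,0)$. (By minimality, none of the new forms is zero.) Put
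\begin{displaymath}
\Phi(x,t)=G(f_1(x)+t,f_2(x),\ldots,f_m(x)).
\end{displaymath}
This is a non-zero polynomial of total degree at most $d$, and its degree $r$ in $t$ is at most $d/j$. Regard it as an element of $K[t]$, where $K=\bF_p(x_1,\ldots,x_n)$. Translating $t$ does not change the leading coefficient. So the leading coefficient of $\Phi$ is that of $G(t,f_2,\ldots,f_m)$, namely $G_r(f_2,\ldots,f_m)$, where $G_r$ is the coefficient of $y_1^r$ in $G$.

Factor $\Phi=c_0(x) \prod_i \pi_i(x,t)^{a_i}$, where the $\pi_i$ are pairwise non-associate irreducible polynomials of positive degree in $t$. We claim that some $a_i$ is not divisible by $\Delta$. Otherwise, $\Phi=G_r(f_2,\ldots,f_m) \, \Pi^{\Delta}$ for a monic $\Pi \in K[t]$; this includes the case $r=0$. Setting $t=0$ shows that $G(f)$ is equivalent to $G_r(f_2,\ldots,f_m)$. This gives a presentation of level $j$ and size $m-1$, contrary to minimality.

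Let $\Psi=\prod_i \pi_i$. By Gauss's lemma, $\Psi$ is square-free in $K[t]$, and it is separable since $p>d$. Thus $D=c_0 \Res_t(\Psi,\partial_t \Psi)$ is non-zero, and it has degree at most $2d^2$. The resultant is divisible by the leading coefficient of $\Psi$ in $t$. So if $D(x) \ne 0$, then $\Psi(x,t)$ keeps its degree in $t$ and has simple roots. It follows that $\Phi(x,t)$ is non-zero and has a root of multiplicity exactly $a_i$, for each $i$.
\end{proof}

\section{Character sums}

\subsection{Sums in one variable}

We need two classical estimates. Let $a \in \bF_p$, and let $I$ be an interval of at most $L \le p$ integers. Suppose that $Q \in \bF_p[t]$ is non-zero of degree at most $d$, and has a root whose multiplicity is not divisible by $\Delta$. Weil's bound \cite[Chapter~II]{schmidt-book} and completion give
\begin{equation} \label{eq:weil}
\sum_{u \in I} e_p(au) \chi(Q(u)) \ll_d p^{1/2} \log p.
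\end{equation}
If $Q$ has degree one then, after a translation of $u$, Burgess's estimates \cite{burgess, burgess-mixed} give
\begin{equation} \label{eq:burgess}
\sum_{u \in I} e_p(au) \chi(Q(u)) \ll_r L^{1-1/r} p^{1/(4(r-1))} (\log p)^2
\end{equation}
for every integer $r \ge 2$. We record these in the form in which they are used.

\begin{lemma} \label{lem:one}
Let $0<\kappa \le 1/8$ and $\eps=\kappa^2/10$. Let $Q$, $a$ and $I$ be as above, and let $\Sigma$ be the sum on the left of \eqref{eq:weil}.
\begin{enumerate}
\item[(a)] If $L=\lfloor p^{1/2+3\kappa/2} \rfloor$, then $p^{2\eps}L^{-1}\Sigma \ll_{d,\kappa} p^{-\kappa}$.
\item[(b)] If $L=\lfloor p^{1/4+3\kappa/2} \rfloor$ and $\deg Q=1$, then $p^{2\eps}L^{-1}\Sigma \ll_{\kappa} p^{-\kappa^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:weil}, as $2\eps<\kappa/2$. For (b), put $\theta=3\kappa/2$ and $r=\lceil 1/\theta \rceil+1$. Then $r-1 \ge 1/\theta$, and $r \le 11/(8\theta)$ since $\theta \le 3/16$. By \eqref{eq:burgess}, we have $L^{-1}\Sigma \ll p^{-\gamma}(\log p)^2$, where
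\begin{displaymath}
\gamma=\frac{1}{r} \Big( \theta-\frac{1}{4(r-1)} \Big) \ge \frac{3\theta}{4r} \ge \frac{6\theta^2}{11}=\frac{27}{22}\kappa^2>\kappa^2+2\eps. \qedhere
\end{displaymath}
\end{proof}

\subsection{Proofs of the theorems}

In each proof we may assume that $p$ is large in terms of $n$, $d$ and $\kappa$. A box with all sides at least an integer $H$ is a disjoint union of $H$-boxes, so it is enough to consider $H$-boxes. We put $\eps=\kappa^2/10$.

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Let $\alpha=1/2$ in case (a) and $\alpha=1/4$ in case (b). Put
\begin{displaymath}
H=\lceil p^{\alpha/k+\kappa} \rceil, \qquad L=\lfloor p^{\alpha+3\kappa/2} \rfloor,
\end{displaymath}
and let $\fB$ be an $H$-box. Since $\kappa \le 1/(4k)$, we have $p^{2\kappa} \le H \le p/2$. By the Schwartz--Zippel lemma, a non-zero polynomial of degree $O_d(1)$ vanishes on a proportion $O_d(1/H)$ of $\fB$.

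Let $n_0$ be as in Proposition~\ref{prop:rank}. As $\eps \ge \kappa^4$, it is bounded by a power of $1/\kappa$ depending only on $d$. Our hypothesis on $F$ excludes alternative (a) of that proposition. We thus have a minimal presentation $(f,G)$ of some level $j \ge k$ and size $m \le n_0$, with $\deg f_1=j$ and $\brk(f_1) \ge R(j,m,\eps)$. Put $g(y)=\chi(G(y))$. By \eqref{eq:same},
\begin{displaymath}
\avg_{x \in \fB} \chi(F(x))=\avg_{x \in \fB} g(f(x))+O(1/H).
\end{displaymath}

We have $p^{-\eps}H^j \ge p^{\alpha+2\kappa-\eps} \ge L$ and $2 \le L \le p$. So Theorem~\ref{thm:transfer} applies, with $j$ in place of $k$. Its implied constant depends only on $n$, $d$ and $\kappa$, because $j \le d$ and $m \le n_0$. Let $b$ be the direction it provides, and let $D$ be the polynomial attached to $b$ by Proposition~\ref{prop:lines}. Using the trivial bound $U_{b,L}\,g \le 1$ where $D$ vanishes, we get
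\begin{displaymath}
\avg_{x \in \fB} \chi(F(x)) \ll p^{2\eps} \max_{D(x) \ne 0} U_{b,L}\,g(f(x))+p^{2\eps}H^{-1}.
\end{displaymath}
The last term is at most $p^{-\kappa}$.

If $D(x) \ne 0$, then $Q(t)=G(f(x)+tb)$ has degree at most $d/j$, and has a root whose multiplicity is not divisible by $\Delta$. In case (a), Lemma~\ref{lem:one}(a) bounds the first term by $O(p^{-\kappa})$. In case (b), we have $d/j<2$, so $Q$ has degree exactly one. Lemma~\ref{lem:one}(b) then bounds the first term by $O(p^{-\kappa^2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $F$ is equivalent to a polynomial $F'$ in $m$ linear forms. Every irreducible factor of $F'$ is a polynomial in those linear forms. Each irreducible polynomial occurs in $F$ and in $F'$ with the same multiplicity modulo $\Delta$, and so $\ed_{\chi}(F) \le m$. Thus the hypothesis $\ed_{\chi}(F)>n_0$ allows us to apply Theorem~\ref{thm:inverse}(a) with $k=2$.
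\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birch}]
Put $H=\lceil p^{1/(4d)+\kappa} \rceil$ and $L=\lfloor p^{1/4+3\kappa/2} \rfloor$, so that $L \le p^{-\eps}H^d$. Let $\fB$ be an $H$-box. We have
\begin{displaymath}
R(d,1,\eps)=1000\,d\,4^{d+1}\kappa^{-6} \le d\,4^{d+6}\kappa^{-6}.
\end{displaymath}
Hence Theorem~\ref{thm:transfer} applies with $k=d$, $m=1$, $f=F$ and $g=\chi$. It gives $b \in \bF_p^{\times}$ such that
\begin{displaymath}
\avg_{x \in \fB} \chi(F(x)) \ll p^{2\eps} \max_{y \in \bF_p} U_{b,L}\,\chi(y)+p^{-1}.
\end{displaymath}
By Lemma~\ref{lem:one}(b), applied to $Q(t)=y+bt$, the right side is $O(p^{-\kappa^2})$.
\end{proof}

\end{document}
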